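\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mult}{mult}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Ga}{\Gamma}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\kk}{\mathbf k}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}

\title[Critical exponent rigidity in $\CAT(-1)$ spaces]{Critical exponent rigidity for arbitrary discrete actions on $\CAT(-1)$ spaces}
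\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a torsion-free discrete group of isometries of a proper $\CAT(-1)$ space has homological dimension at most $\delta+1$ relative to its parabolic subgroups, where $\delta$ is the critical exponent. Equality holds exactly for lattices in an isometrically embedded real hyperbolic space. No finiteness is assumed of the group or of the action. The same holds for cohomological dimension if the group is finitely generated or $\delta>1$, and it fails for an infinitely generated group with $\delta=1$. We also prove rational versions of the inequalities for groups with arbitrary torsion. As an application, every finitely generated discrete group with $\delta<1$ is virtually free and geometrically finite.
\end{abstract}

\maketitle

\section{Introduction}

Fix a proper $\CAT(-1)$ space $X$, a point $o\in X$, and a non-elementary discrete group $\Ga<\Isom(X)$. We assume throughout that the critical exponent
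\[
\delta=\delta(\Ga):=\inf\Bigl\{s>0:\sum_{\gamma\in\Ga}e^{-sd(o,\gamma o)}<\infty\Bigr\}
\]
is finite. Let $\cP$ contain one subgroup from each conjugacy class of maximal parabolic subgroups that are not locally finite. We write $\hd(\Ga,\cP)$ and $\cd(\Ga,\cP)$ for the relative homological and cohomological dimensions \cite{BE}. These are the usual dimensions of $\Ga$ when $\cP$ is empty.

Call $\Ga$ an \emph{$\HH^m$-lattice} if it preserves a convex subset of $X$ isometric to $\HH^m$ and acts on it with finite covolume. Such a group has $\delta=m-1$, and if it is torsion-free then both dimensions equal $m$. Our main result says that these groups are the only extremal ones.

\begin{theorem}\label{thm:main}
If $\Ga$ is torsion-free, then
\[
\hd(\Ga,\cP)\le\delta(\Ga)+1,
\]
and equality holds if and only if $\Ga$ is an $\HH^m$-lattice with $m=\delta(\Ga)+1$. If in addition $\Ga$ is finitely generated or $\delta(\Ga)>1$, both assertions hold for $\cd(\Ga,\cP)$.
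\end{theorem}

\begin{remark}
For convex cocompact $\Ga$, the limit set has Hausdorff dimension $\delta$ and topological dimension $\cd(\Ga)-1$ \cite{BM}. In that case Theorem \ref{thm:main} is the rigidity theorem of Bonk and Kleiner \cite{BK02,BK04}. In Theorem \ref{thm:main} the group may be geometrically infinite or infinitely generated, and $X$ need not be a manifold or have bounded geometry. The hypothesis in the last sentence cannot be dropped, as Proposition \ref{prop:example} shows. We do not treat the cohomological dimension of infinitely generated groups with $\delta<1$.
\end{remark}

Selberg's lemma is not available for $\CAT(-1)$ spaces, so groups with torsion need a separate statement.

\begin{theorem}\label{thm:torsion}
Let $\Ga$ have arbitrary torsion. Then $\hd_\Q(\Ga,\cP)\le\delta+1$, and $\cd_\Q(\Ga,\cP)\le\delta+1$ if $\delta\ge1$. If $\Ga$ is finitely generated and $\delta<1$, then $\Ga$ is virtually free and geometrically finite.
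\end{theorem}

\begin{remark}
Liu and Wang \cite{LW} proved the last assertion for torsion-free groups, and Hou \cite{Hou} proved it for accessible groups. Theorem \ref{thm:torsion} shows that accessibility is automatic. For torsion-free groups we also reach the endpoint: a finitely generated group with $\delta\le1$ is either free or a cocompact $\HH^2$-lattice (Proposition \ref{prop:vanish} and Lemma \ref{lem:cd}).
\end{remark}

Theorem \ref{thm:main} applies to subgroups about which very little is known, such as edge groups of splittings. The following was proved by Besson, Courtois and Gallot \cite{BCG08} for closed Riemannian manifolds with curvature at most $-1$.

\begin{corollary}
Let $G<\Isom(X)$ be a discrete Poincar\'e duality group of dimension $n\ge3$ without parabolic elements. If $G$ splits non-trivially over a subgroup $C$, then $\delta(C)\ge n-2$, with equality if and only if $C$ is a cocompact $\HH^{n-1}$-lattice.
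\end{corollary}

\begin{proof}
The vertex groups have infinite index, hence dimension less than $n$ \cite{Strebel}. The Mayer--Vietoris sequence gives $\hd(C)\ge n-1\ge2$. So $C$ is non-elementary and Theorem \ref{thm:main} applies.
\end{proof}

The closest earlier results are the following.
\begin{enumerate}
\item[$\bullet$] The first rigidity theorem of this kind is Bowen's \cite{Bowen}, for quasi-Fuchsian groups. Bourdon \cite{Bourdon} treated convex cocompact actions of uniform rank one lattices on $\CAT(-1)$ spaces.
\item[$\bullet$] For $X=\HH^n$, Kapovich \cite{Kap} proved the homological inequality, and rigidity for geometrically finite groups. He conjectured the cohomological inequality and its rigidity for finitely generated Kleinian groups \cite[Conjecture 1.4]{Kap}. That statement follows from the special case $X=\HH^n$ of Theorem \ref{thm:main}. (He omits cusps of rank one from $\cP$, which can only decrease cohomology in degrees at least two.)
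\item[$\bullet$] Connell, McReynolds and Wang \cite{CMW} proved the homological inequality for pinched negatively curved manifolds without parabolics. They proved the cohomological one under a growth condition on the Patterson--Sullivan measures.
\end{enumerate}

\subsection*{The method}
Following Kapovich \cite{Kap}, we iterate the natural map of Besson, Courtois and Gallot \cite{BCG07} to shrink cycles. Section \ref{sec:natural} builds this map in a singular space and proves its sharp Jacobian bound from a covariance inequality.

When $\delta=m-1$ the contraction of $m$-volume is not uniform, and the iterates of a cycle might escape to infinity. The main new observation is that the points where contraction is weak form, locally, an almost isometric copy of a subset of $\R^m$. A chain concentrated near this set has a locally constant multiplicity (Section \ref{sec:chains}). Multiplicities do not change under iteration, and this prevents escape. They also confine fillings to compact sets, which lets us pass from homology to cohomology.

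The principle that cycles of small volume are trivial is Gromov's. We use it through the width theorem of \cite{LLNR,Pap}.

\begin{question}
Does the rigidity in Theorem \ref{thm:main} hold for $\hd_\Q$ when $\Ga$ has finite subgroups of unbounded order?
\end{question}

\section{$\CAT(-1)$ geometry}

\subsection{Busemann functions and Patterson measures}
See \cite{BH} for background. For $x,z\in X$ and $\xi\in\partial_\infty X$, let $c_\xi$ be the ray from $x$ to $\xi$, and put
\[
b_x^z(\xi)=\lim_{t\to\infty}\bigl(d(z,c_\xi(t))-t\bigr),\qquad u_x^z=\exp b_x^z .
\]
Then $|b_x^z|\le d(x,z)$ and $b_x^y+b_y^z=b_x^z$. Along a unit speed geodesic, the functions $z\mapsto\cosh d(y,z)$ and $z\mapsto u_x^z(\xi)$ satisfy $f''\ge f$ in the sense of distributions. Hence they, and their averages, satisfy
\begin{equation}\label{eq:convex}
f(t)\ge f(0)\cosh t+f'(0^+)\sinh t\qquad(t\ge0).
\end{equation}
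Let $\varphi_t$ move each point a distance $t$ toward $\xi$. If $b_x^z(\xi)=0$, then
\begin{equation}\label{eq:horo}
\sinh\tfrac12d(\varphi_tx,\varphi_tz)\le e^{-t}\sinh\tfrac12d(x,z).
\end{equation}
We write $\rho_x$ for the visual metric at $x$.

We have $\delta>0$. Patterson's construction \cite{BuMo} gives a $\Ga$-invariant function $\phi>0$ on $X$ and an equivariant family of probability measures $\nu_x$, with support the limit set $\Lambda$, such that
\begin{equation}\label{eq:PS}
\phi(z)\,\nu_z=(u_x^z)^{-\delta}\,\phi(x)\,\nu_x .
\end{equation}
Write $\E_x$ for integration against $\nu_x$. Then $\phi(z)/\phi(x)=\E_x[(u_x^z)^{-\delta}]$, and the density of $\nu_z$ with respect to $\nu_x$ lies between $e^{\pm2\delta d(x,z)}$.

\subsection{The thin part}
Let $\Ga_\epsilon(x)$ be the group generated by the $\gamma\in\Ga$ with $d(x,\gamma x)<\epsilon$. We need a Margulis lemma without bounded geometry. We derive it from \cite[Corollary 11.2]{BGT}, which states the following. For every $N$ there is $N'$ such that a group generated by a finite symmetric set $S\ni1$ is virtually nilpotent whenever it has a finite subset $A\supset S^{N'}$ with $|A^2|\le N|A|$. Related arguments appear in \cite{BCGS,BF}.

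\begin{lemma}\label{lem:margulis}
There is $\mu>0$ such that $\Ga_\mu(x)$ is elementary for every $x\in X$.
\end{lemma}

\begin{proof}
Let $\mu<2$. Suppose that $H=\Ga_\mu(x)$ is non-elementary, and let $S$ be its defining generating set. Put $L_n=\inf_y\max_{g\in S^n}d(y,gy)$. Then $L_n\le n\mu$ and $L_{2n}\le2L_n$, and $L_n\to\infty$ because $H$ contains a loxodromic element. So there is $n\ge2/\mu$ with $2\le L_n<4$. Choose $y$ with $d(y,gy)\le4$ for all $g\in S^n$.

We claim that, for some $c=c(\delta)>0$, no $\rho_y$-ball of radius $c$ has $\nu_y$-measure above $1-c$. Suppose that the ball centered at $\eta$ does. Let $g\in S^n$, and write $o(1)$ for terms that tend to $0$ with $c$. The measures $g_*\nu_y=\nu_{gy}$ and $\nu_y$ are uniformly comparable, so $\rho_y(\eta,g\eta)=o(1)$. The function $b_y^{gy}$ has a universal modulus of continuity, and $\E_y[(u_y^{gy})^{-\delta}]=1$. Hence $b_y^{gy}(\eta)=o(1)$. By \eqref{eq:horo}, the point at distance $10$ along the ray $[y,\eta)$ is then moved by at most $1+o(1)$ by every $g\in S^n$. This contradicts $L_n\ge2$.

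For $g\in H$, the set of $\xi$ such that $[y,\xi)$ misses $B(gy,D)$ has $\rho_{gy}$-diameter $O(e^{-D})$. So for some $D=D(\delta)\ge1$ its complement has $\nu_{gy}$-measure at least $c$, and hence $\nu_y$-measure at least $ce^{-\delta d(y,gy)}$.

Let $A=\{g\in H:d(y,gy)\le4D\}$. Choose a maximal family $g_1,\dots,g_k\in A^2$ with the points $g_iy$ pairwise more than $4D$ apart. A ray from $y$ meets at most five of the balls $B(g_iy,D)$, so $k\le5e^{8\delta D}/c$. Also $A^2\subset\bigcup g_iA$ and $S^n\subset A$. If $\mu$ is small in terms of $\delta$, it follows that $H$ is virtually nilpotent. This is impossible for a non-elementary group.
\end{proof}

For $\epsilon\le\mu$ let $T_\epsilon=\{x:\Ga_\epsilon(x)\text{ is infinite}\}$. It is the disjoint union of the open sets $T_\epsilon(G)=\{x\in T_\epsilon:\Ga_\epsilon(x)\subset G\}$, where $G$ runs over the maximal infinite elementary subgroups. Let $T^c_\epsilon$ be the union over the parabolic $G$.

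A parabolic group $G$ preserves the horospheres at its fixed point. By \eqref{eq:horo}, the flow $\varphi_t$ toward that point preserves $T_\epsilon(G)$. If $S\subset G$ is a finite set generating an infinite group, the flow pushes every compact set into the convex set $\{x:d(x,sx)<\epsilon\ \forall s\in S\}\subset T_\epsilon(G)$. So $T_\epsilon(G)$ is weakly contractible, unless $G$ is locally finite, in which case it is empty.

Let $\cE\supset\cP$ represent the conjugacy classes of those $G$ with $T_\mu(G)\ne\emptyset$. The groups in $\cE\setminus\cP$ are virtually cyclic.

The next lemma combines the growth estimate in \cite[Section 4]{LW} with an argument from \cite{DOP}.

\begin{lemma}\label{lem:parabolic}
If $\delta\le1$, every finitely generated parabolic subgroup $P<\Ga$ is virtually cyclic.
\end{lemma}

\begin{proof}
Let $\xi$ be the fixed point of $P$. Choose a compact set $Z\subset\partial_\infty X\setminus\{\xi\}$ with $\nu_o(Z)>0$. Its $P$-translates have bounded overlap, and $\nu_o(pZ)\ge e^{-\delta d(o,po)}\nu_o(Z)$. So $\sum_{p\in P}e^{-d(o,po)}<\infty$.

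Each generator moves $\varphi_t(o)$ by $O(e^{-t})$. Taking $t=\log|p|$, where $|p|$ is word length, gives $d(o,po)\le2\log|p|+O(1)$. Thus $\sum_{p\ne1}|p|^{-2}<\infty$, and word balls of radius $n$ have $o(n^2)$ elements. By Gromov's theorem \cite{Gromov} and the Bass--Guivarc'h formula, $P$ is virtually cyclic.
\end{proof}

\subsection{Chains and volume}\label{sec:volume}
Let $\kk=\Z$ if $\Ga$ is torsion-free and $\kk=\Q$ otherwise. Let $W$ be a right $\kk\Ga$-module. A \emph{chain} is an element $s=\sum w_i\otimes\sigma_i$ of $W\otimes_\Ga S_*(X)$, where $S_*$ denotes singular chains. These are tensor products with projective modules, so
\[
H_*(\Ga,\cP;W)=H_*(X,T^c_\epsilon;W).
\]
Classes and homologies can be represented by Lipschitz simplices. For $j\ge2$ we have $H_j(G;W)=0$ for all $G\in\cE\setminus\cP$. Therefore
\begin{equation}\label{eq:inj}
H_j(\Ga,\cP;W)\to H_j(\Ga,\cE;W)\quad\text{is injective for }j\ge2 .
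\end{equation}

Put $M=\Ga\backslash X$. We identify invariant subsets of $X$ with subsets of $M$. The support $|s|$ is the union of the images of the simplices of $s$, and $N_t(A)$ is the open $t$-neighborhood of $A$.

A Lipschitz map $g$ from a domain in $\R^n$ to $X$ has a metric differential almost everywhere \cite{Kir}. Since $X$ is $\CAT(0)$, this differential is a Euclidean seminorm \cite{KS}. Let $Jg$ be its volume density. For a Lipschitz $n$-chain $s$, let $\|s\|$ be the measure $\sum_i(\sigma_i)_*(J\sigma_i\,dp)$ on $M$, and put $\Vol(s)=\|s\|(M)$. The coefficients are ignored here. By the area formula, the Hausdorff content satisfies $\cH^n_\infty(|s|\cap U)\le C\|s\|(U)$.

We also use \emph{admissible} chains. These are countable sums of Lipschitz simplices, of finite volume, such that for each $\epsilon$ all but finitely many simplices lie in $T^c_\epsilon$. They are locally finite. Discarding the simplices in $T^c_\epsilon$ leaves a finite chain.

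If $e$ is a Lipschitz chain in $T^c_\epsilon$ of degree $n-1\ge1$, let $c(e)$ be the $n$-chain swept out by $\varphi_t(e)$ for $t\ge0$. Orient it so that $\partial c(e)+c(\partial e)=-e$. By \eqref{eq:horo} its Jacobian at time $t$ is $O(e^{-(n-1)t})$, so $c(e)$ is admissible. A relative cycle $z$ of degree $n\ge2$ thus gives an admissible cycle $\hat z=z+c(\partial z)$.

\section{The natural map}\label{sec:natural}

\subsection{The Jacobian estimate}
For $x\in X$ put $G_x(z)=\E_x[u_x^z]$. If $z\to\eta\in\partial_\infty X$, then $u_x^z(\xi)\to\infty$ for all $\xi\ne\eta$. So $G_x$ attains its minimum at some point $y$, and \eqref{eq:convex} gives
\begin{equation}\label{eq:min}
G_x(z)\ge G_x(y)\cosh d(y,z)\qquad(z\in X).
\end{equation}
In particular $y$ is unique. Setting $F(x)=y$ defines a $\Ga$-equivariant map $F\colon X\to X$.

\begin{proposition}\label{prop:jac}
The map $F$ is $(\delta+1)$-Lipschitz. For every Lipschitz map $g$ from a domain in $\R^n$ to $X$,
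\[
J(F\circ g)\le\Bigl(\frac{\delta+1}{n}\Bigr)^nJg\quad\text{almost everywhere}.
\]
\end{proposition}

\begin{proof}
Let $y=F(x)$ and $y'=F(x')$. Let $\omega$ be the probability measure proportional to $u_x^y\,\nu_x$. Put $A=b_x^{x'}$ and $B=b_y^{y'}$. Multiplying the inequalities \eqref{eq:min} for $x$ and $x'$, and using \eqref{eq:PS}, gives
\begin{equation}\label{eq:cov}
\cosh^2d(y,y')\le\frac{G_x(y')\,G_{x'}(y)}{G_x(y)\,G_{x'}(y')}
=\frac{\omega(e^{B})\,\omega(e^{-(\delta+1)A})}{\omega(e^{B-(\delta+1)A})}.
\end{equation}
The logarithm of the right side is
\[
(\delta+1)\int_0^1\!\!\int_0^1\operatorname{Cov}_{s,t}(A,B)\,ds\,dt,
\]
where the covariance is taken for the probability measure proportional to $e^{sB-t(\delta+1)A}\omega$. Hence
\[
2\log\cosh d(y,y')\le(\delta+1)\,d(x,x')\,d(y,y').
\]
The function $2\log(\cosh D)/D$ is increasing, and asymptotic to $D$ at $0$. As $X$ is geodesic, the Lipschitz bound follows.

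By the theorems of Rademacher and Fubini, almost every point $p$ has two properties. First, $g$ and $F\circ g$ are metrically differentiable at $p$. Second, for almost every $\xi$, the compositions of the Busemann function of $\xi$ with $g$ and with $F\circ g$ are differentiable at $p$.

Fix such a $p$ and put $x=g(p)$. We may assume $Jg(p)>0$. Choose linear coordinates in which the two metric differentials are $|v|$ and $|\mathsf Dv|$, where $\mathsf D=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\ge0$. The two Busemann differentials then have the form $\langle\alpha_\xi,v\rangle$ and $\langle\beta_\xi,\mathsf Dv\rangle$ with $|\alpha_\xi|,|\beta_\xi|\le1$. We take $\beta_\xi$ in the range of $\mathsf D$. Since $y$ minimizes $G_x$, we have $\omega(\beta)=0$.

Apply \eqref{eq:cov} with $x'=g(p+tv)$, take logarithms, divide by $t^2$, and let $t\to0$. Dominated convergence gives
\begin{equation}\label{eq:inf}
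|\mathsf Dv|^2\le(\delta+1)\,\omega\bigl(\langle\alpha,v\rangle\langle\beta,\mathsf Dv\rangle\bigr).
\end{equation}
Taking $v$ to be a basis vector gives $\lambda_i\le(\delta+1)\,\omega(\alpha_i\beta_i)$. So
\begin{equation}\label{eq:trace}
\sum_i\lambda_i\le(\delta+1)\,\omega\langle\alpha,\beta\rangle\le\delta+1 .
\end{equation}
The inequality of arithmetic and geometric means finishes the proof.
\end{proof}

The map $F$ and the geodesic homotopy from the identity to $F$ carry $T_\epsilon(G)$ into $T_{(\delta+1)\epsilon}(G)$ for small $\epsilon$. For a cycle $\hat z$ as in Section \ref{sec:volume}, the homotopy sweeps out a chain $\tau\hat z$ with $\partial\tau\hat z=\hat z-F\hat z$. This chain is admissible, because $d(x,Fx)$ grows at most linearly along the cones while their Jacobians decay exponentially.

\subsection{Flat points}
In the rest of this section $\delta=k=m-1$, where $m\ge2$ is an integer. Implied constants depend only on $m$.

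\begin{definition}
A point $x$ is \emph{$\ve$-flat} if there are Borel maps $\theta\colon\partial_\infty X\to S^{m-1}$ and $\psi\colon\partial_\infty X\to[0,2]$ with the following properties. First,
\[
\E_x[\psi]\le\ve,\qquad|\E_x[\theta]|\le\ve,\qquad\|m\E_x[\theta\otimes\theta]-I\|\le\ve .
\]
Second, for each $z\in X$, with $d=d(x,z)$, there is $v\in\R^m$ with $|v|\le\sinh d$ and
\begin{equation}\label{eq:flat}
u_x^z\ge\cosh d-\langle v,\theta\rangle-\psi\sinh d\quad\text{almost everywhere}.
\end{equation}
Let $K_\ve$ be the closure of the set of $\ve$-flat points, and let $K_0=\bigcap_{\ve>0}K_\ve$.
\end{definition}

\begin{proposition}\label{prop:gap}
For each $\ve>0$ there is $c_\ve>0$ such that, for every Lipschitz map $g$ from a domain in $\R^m$ to $X$, we have $J(F\circ g)\le(1-c_\ve)Jg$ almost everywhere outside $g^{-1}(K_\ve)$.
\end{proposition}

\begin{proof}
Keep the notation of the previous proof, with $n=m$. Suppose $\prod\lambda_i\ge1-c$, and write $o(1)$ for terms that tend to $0$ with $c$, uniformly. We show that $x$ is $o(1)$-flat.

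By \eqref{eq:trace}, $\mathsf D=I+o(1)$ and $\omega\langle\alpha,\beta\rangle=1-o(1)$. Hence $\omega(|\alpha-\beta|^2)$, $\omega(1-|\alpha|)$ and $\omega(\alpha)$ are all $o(1)$. By \eqref{eq:inf}, $m\,\omega(\alpha\otimes\alpha)\ge(1-o(1))I$. Its trace is at most $m$, so it equals $I+o(1)$. Put
\[
\theta=-\alpha/|\alpha|,\qquad\psi=\sqrt{2-2|\alpha|},
\]
with $\theta$ arbitrary where $\alpha=0$. The three moment conditions hold with $\omega$ in place of $\nu_x$.

To prove \eqref{eq:flat}, it suffices to treat $z$ in a fixed countable dense set. So we may assume that $d(z,g(\cdot))$ is differentiable at $p$, with gradient $-\zeta$ where $|\zeta|\le1$. Put $x_t=g(p+t\theta_\xi)$, and let $c_\xi$ be the ray from $x$ to $\xi$. The $\CAT(0)$ inequality gives
\[
d(x_t,c_\xi(t))^2\le d(x_t,x)^2+2t\,b_x^{x_t}(\xi)+t^2=t^2\psi(\xi)^2+o(t^2)\qquad(t\to0).
\]
So the right derivative of $d(z,c_\xi(t))$ at $0$ is at least $-\langle\zeta,\theta_\xi\rangle-\psi(\xi)$. Apply \eqref{eq:convex} to $\cosh d(z,c_\xi(t))$, multiply by $2e^{-t}$, and let $t\to\infty$. This gives \eqref{eq:flat} with $v=\zeta\sinh d$.

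It remains to show that $d(x,y)=o(1)$, for then $d\omega/d\nu_x=1+o(1)$. The function $z\mapsto\omega(b_x^z)$ is convex on $[x,y]$ and vanishes at $x$. Its derivative at $y$ in the direction of $x$ equals that of $\log G_x$, so it is non-negative. Hence the function is non-positive on $[x,y]$. For $z\in[x,y]$ with $d=d(x,z)\le1/10$, \eqref{eq:flat} therefore gives
\[
0\ge\omega(b_x^z)\ge\tfrac12\bigl(1-\tfrac1m\bigr)d^2-O(d^3)-o(1).
\]
Since $m\ge2$, this forces $d(x,y)=o(1)$.
\end{proof}

The next lemma says that $K_\ve$ looks locally like a subset of $\R^m$.

\begin{lemma}\label{lem:chart}
Let $0\le\ve\le1$. To each $x\in K_\ve$ one can attach a Borel map $\theta^x$ from $\partial_\infty X$ to the closed unit ball of $\R^m$, with $|\E_x\theta^x|\le\ve$, as follows. Put
\[
\pi_x(z)=-m\,\E_x[b_x^z\,\theta^x],
\]
an $m$-Lipschitz map $X\to\R^m$. For $z,z'\in K_\ve\cap B(x,t)$, with $t$ small in terms of $m$, and $d=d(x,z)$:
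\begin{enumerate}
\item[(a)] $\phi(z)/\phi(x)=1+O(d^3+\ve)$ and $m\E_x[(b_x^z)^2]=d^2+O(d^3+\ve)$;
\item[(b)] $u_x^z=\cosh d-\langle v,\theta^x\rangle+O(d^3+\ve)$ in $L^1(\nu_x)$, where $v=\pi_x(z)+O(d^2+\ve)$;
\item[(c)] $b_x^z=-\langle\pi_x(z),\theta^x\rangle+O(d^2+\ve)$ in $L^1(\nu_x)$;
\item[(d)] $|\pi_x(z)-\pi_x(z')|^2=d(z,z')^2+O(t^3+\ve)$.
\end{enumerate}
For $x\in K_0$, a single map $\theta^x$ works for all $\ve$.
\end{lemma}

\begin{proof}
Suppose first that $x$ is $\ve$-flat, and let $z$ be any nearby point. Let $\Delta\ge0$ be the difference of the two sides of \eqref{eq:flat}. Expand $(u_x^z)^{-k}$ to second order and use $k+1=m$. For some $c>0$ this gives
\begin{equation}\label{eq:taylor}
\frac{\phi(z)}{\phi(x)}\le1-\frac k2\bigl(\sinh^2d-|v|^2\bigr)-c\,\E_x[\Delta]+O(d^3+\ve).
\end{equation}
In particular $\phi(z)/\phi(x)\le1+O(d^3+\ve)$. By continuity this bound holds for all $x\in K_\ve$.

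If $z\in K_\ve$, we may exchange $x$ and $z$ in that bound. So both non-positive terms in \eqref{eq:taylor} are $O(d^3+\ve)$. This gives the first part of (a), the expansion in (b), and $|v|^2=d^2+O(d^3+\ve)$.

Taking logarithms, $b_x^z=-\langle v,\theta\rangle+O(d^2+\ve)$ in $L^1$. Both $b_x^z$ and $\langle v,\theta\rangle$ are $O(d)$ pointwise. Multiplying by $\theta$, or squaring, and then integrating gives the rest of (a)--(c). By continuity, (a) holds for all pairs of nearby points of $K_\ve$.

For (d), compute $m\E_x[(b_z^{z'})^2]$ up to $O(t^3+\ve)$ in two ways. By (c) it is $|\pi_x(z)-\pi_x(z')|^2$. By (a) at $z$, and since $d\nu_z/d\nu_x=1+O(t)$, it is $d(z,z')^2$.

In general, choose $\ve$-flat points $x_n\to x$. If $x\in K_0$, choose them $\ve_n$-flat with $\ve_n\to0$. Let $\theta^x$ be a weak limit in $L^2(\nu_x)$ of their maps $\theta$. Then $\pi_{x_n}\to\pi_x$ pointwise along a subsequence, and the $L^1$ norm is weakly lower semicontinuous. So all the estimates pass to the limit.
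\end{proof}

\subsection{Flat sets without holes}

\begin{proposition}\label{prop:rigid}
Let $R>0$ be small in terms of $m$. Let $\Sigma\ne\emptyset$ be open and closed in $K_0$, and suppose that
\[
\pi_x\bigl(K_0\cap\bar B(x,23R)\bigr)\supset\{p\in\R^m:|p|<20R\}\quad\text{for all }x\in\Sigma .
\]
Then $\Ga$ preserves a convex subset $Y\subset X$ isometric to $\HH^m$, and $\Lambda=\partial_\infty Y$.
\end{proposition}

\begin{proof}
Fix $x\in\Sigma$ and write $\theta=\theta^x$. We use Lemma \ref{lem:chart} with $\ve=0$.

\emph{Step 1: $\pi_x$ is a bi-Lipschitz chart.} Choose $z_1,\dots,z_m\in K_0\cap\bar B(x,23R)$ with $\pi_x(z_i)=Re_i$, where $e_i$ is the standard basis. Let $z\in K_0\cap\bar B(x,23R)$. Apply (c) at $x$ and at $z$ to $b_x^{z_i}=b_z^{z_i}-b_z^x$. This gives
\begin{equation}\label{eq:align}
\theta=Q\theta^z+O(R)\quad\text{in }L^1,
\end{equation}
where the matrix $Q$ has rows $(\pi_z(z_i)-\pi_z(x))/R$. By (d), $Q$ is orthogonal up to $O(R)$. For any $z'\in K_0\cap\bar B(x,23R)$ we get
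\[
\pi_x(z')-\pi_x(z)=-m\E_x[b_z^{z'}\theta]=Q\pi_z(z')+O(R)\,d(z,z').
\]
Also $|\pi_z(z')|=(1+O(R))\,d(z,z')$ by (d). So $\pi_x$ maps a neighborhood of $x$ in $\Sigma$ onto a ball by a bi-Lipschitz homeomorphism.

By (a), $\phi$ is therefore locally constant on $\Sigma$. Let $z\to x$ along a line in the chart, and compare (a) with (c). This gives $m\E_x[\theta\otimes\theta]=I$. Since $|\theta|\le1$, we conclude that $|\theta|=1$ almost everywhere. The same holds at every point of $\Sigma$.

\emph{Step 2: the functions $u_x^z$ span a space of dimension $m+1$.} For $z\in\Sigma$ near $x$ put
\[
a(z)=\E_x[u_x^z],\qquad f(z)=u_x^z/a(z),\qquad v(z)=-m\E_x[f(z)\theta].
\]
On $B(x,t)$ the map $v-\pi_x$ is $O(t)$-Lipschitz. So $v$ is also a bi-Lipschitz chart near $x$, and we regard $f$ as a function of $v$.

Let $V_z=u_x^z\cdot\operatorname{span}(1,\theta^z_1,\dots,\theta^z_m)\subset L^1(\nu_x)$. By \eqref{eq:align}, the linear map $h\mapsto(\E_x[h],\E_x[h\theta])$ has a uniformly bounded inverse on $V_z$. This map annihilates the second difference
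\[
f(v+w)+f(v-w)-2f(v).
\]
By (b) at the point $z$ with coordinate $v$, the second difference lies within $O(|w|^3)$ of $V_z$. Hence it is $O(|w|^3)$, and so $f$ is affine. By (b) at $x$, its derivative is $-\theta$. Thus, for almost every $\xi$ and all $z\in\Sigma$ near $x$,
\begin{equation}\label{eq:linear}
u_x^z(\xi)=a(z)\bigl(1-\langle v(z),\theta_\xi\rangle\bigr).
\end{equation}
It follows that $V_z=V_x$. Since $\phi$ is locally constant, $a^k=\E_x[(1-\langle v,\theta\rangle)^{-k}]$.

\emph{Step 3: $\theta$ is uniformly distributed.} By \eqref{eq:linear}, $b=b_x^z(\xi)$ is a smooth function of $v$. By (c), its differential at $z$ is $-\langle\theta^z_\xi,d\pi_z\rangle$. By Step 1 at $z$, this differential has length one for the metric $g_z=m\E_z[db\otimes db]$.

Let $S=\E_x[\theta\otimes\theta\otimes\theta]$. Up to terms $O(|v|^2)$,
\[
db=v-\theta-\langle v,\theta\rangle\theta,\qquad\frac{d\nu_z}{d\nu_x}=1+k\langle v,\theta\rangle,\qquad g_z=I+m(k+2)S(v,\cdot,\cdot).
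\]
Therefore $1=|db|^2_{g_z}=1-m(k+2)S(v,\theta,\theta)+O(|v|^2)$. So $S(\cdot,\theta,\theta)=0$ almost everywhere, and $|S|^2=\E_x[S(\theta,\theta,\theta)]=0$.

We now argue as in the Pick--Berwald characterization of quadrics. For $h=a-\langle w,\theta\rangle\in V_x$ near $1$, put $N(h)=\E_x[h^{-k}]^{-2/k}$. Since $S=0$, we have $N=a^2-|w|^2+O(|w|^4)$. So the third derivative of $N$ vanishes at $h=1$.

Multiplication by $u_x^z$ identifies the corresponding function for $z$ with $N$. Hence the third derivative vanishes at every $u_x^z$, and by homogeneity on a neighborhood of $1$. Thus $N=a^2-|w|^2$, that is,
\[
\E_x\bigl[(1-\langle v,\theta\rangle)^{-k}\bigr]=(1-|v|^2)^{-k/2}.
\]
This identity determines all moments of $\theta$. The uniform distribution on $S^{m-1}$ satisfies it, because the Poisson kernel of $\HH^m$ has mean one. So $\theta$ is uniformly distributed.

\emph{Step 4: conclusion.} The point $j(z)=(a,av)$ lies on the hyperboloid $\HH^m$. By \eqref{eq:linear}, $b_x^z(\xi)$ is the value at $j(z)$ of the Busemann function of $\theta_\xi\in\partial_\infty\HH^m$. As $\theta$ has full support, $j$ is $1$-Lipschitz. By (a), $j$ preserves distances to first order, so $j^{-1}$ is $1$-Lipschitz on a small ball. Hence $j$ is a local isometry.

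Let $Y$ be the component of $\Sigma$ containing $x$. It is closed, connected and locally convex, hence convex. Being complete, simply connected and locally isometric to $\HH^m$, it is isometric to $\HH^m$.

For almost every $\xi$, the Busemann function of $\xi$ restricts near every point of $Y$ to a Busemann function of $Y$. So it decreases at unit speed along the ray of $Y$ from $x$ in direction $\theta_\xi$, and this ray ends at $\xi$. Thus $\nu_x$ is the uniform measure on $\partial_\infty Y$, and $\Lambda=\partial_\infty Y$. Finally, $Y$ is the union of the geodesics with endpoints in $\Lambda$, so it is $\Ga$-invariant.
\end{proof}

\section{Chains of small content}\label{sec:chains}

In this section $m\ge2$, and $C$ denotes constants depending only on $m$. We use the following standard fact \cite[VI.7.8]{Bredon}, which holds with local coefficients. If $U$ is open in an $m$-manifold $N$, then a class in $H_m(N,U)$ vanishes when its local degree vanishes at every point of $N\setminus U$.

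\subsection{Multiplicities}\label{sec:mult}
In this subsection and the next we use only that $X$ is $\CAT(0)$, so the results may be rescaled. Let $\kappa,\eta>0$ be small in terms of $m$.

Let $K\subset X$ be closed and invariant, and assume that each $x\in K$ has a \emph{chart}. By this we mean an $m$-Lipschitz map $\pi\colon X\to\R^m$ with $\pi(x)=0$ which changes distances between points of $K\cap B(x,100)$ by at most $\kappa$. Put
\[
h=d(\cdot,K),\qquad\Omega=\{p\in\R^m:|p|<20\}\times(0,1/m).
\]
Comparing $z$ with a nearest point of $K$ shows that
\begin{equation}\label{eq:proper}
z\in B(x,50),\quad|\pi(z)|\le20,\quad h(z)\le1/m\quad\Longrightarrow\quad z\in B(x,23).
\end{equation}

Let $s$ be a locally finite $m$-chain in $X$ with coefficients in an abelian group. For example, $s$ may be the lift of a chain as in Section \ref{sec:volume}. We say that $s$ is \emph{$\eta$-close at $x$} if
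\[
|\partial s|\cap B(x,60)=\emptyset\quad\text{and}\quad\cH^m_\infty\bigl((|s|\cap B(x,60))\setminus K\bigr)\le\eta .
\]

Suppose that $(p,t)\in\Omega$ is not in the image of $|s|\cap B(x,50)$ under $(\pi,h)$. By \eqref{eq:proper}, the set $|s|\cap B(x,50)\cap\{h<t\}\cap\pi^{-1}(p)$ is compact, and it is open in $|s|\cap\pi^{-1}(p)$. Let $w(p,t)$ be the local degree of $\pi$ on $s$ along this set. The function $w$ is locally constant where it is defined.

If $s$ is $\eta$-close at $x$, the subset of $\Omega$ where $w$ is undefined has $m$-content at most $C\eta$. The segment joining two random points of $\Omega$ meets a given ball of radius $\varrho$ with probability at most $C\varrho^m$. So $w$ takes a single value outside a set of measure $C\eta$. We call this value the \emph{multiplicity} $\mult_x(s)$.

\begin{lemma}\label{lem:mult}
Let $s$ be $\eta$-close at $x\in K$.
\begin{enumerate}
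\item[(i)] If $s$ is also $\eta$-close at $x'\in K$ and $d(x,x')\le5$, then $\mult_{x'}(s)=\pm\mult_x(s)$, for any choice of charts.
\item[(ii)] If $s'$ is $\eta$-close at $x$, and $s-s'=\partial a$ with $\cH^{m+1}_\infty(|a|\cap B(x,60))\le\eta$, then $\mult_x(s)=\mult_x(s')$.
\item[(iii)] If $\mult_x(s)\ne0$, then $\pi(|s|\cap B(x,23))$ covers $\{|p|<20\}$ up to a set of measure $C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\pi'$ be a chart at $x'$. Isometries between subsets of $\R^m$ extend to $\R^m$. So, by compactness, for small $\kappa$ there is an isometry $I$ with $|I\pi-\pi'|\le1/10$ on $K\cap B(x,90)$. Then $|I\pi-\pi'|\le2.1$ on $B(x,60)\cap\{h\le1/m\}$.

Let $\pi_\lambda$ be the linear homotopy from $I\pi$ to $\pi'$. By \eqref{eq:proper}, a point of this set with $|\pi_\lambda|<10$ for some $\lambda$ lies in $B(x,23)\cap B(x',23)$. By homotopy invariance, $w'(p,t)=\pm w(I^{-1}p,t)$ for $|p|<10$, unless $(p,t)=(\pi_\lambda(z),h(z))$ for some $\lambda$ and some such point $z\in|s|\setminus K$. The exceptional pairs have measure at most $C\eta$.

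(ii) The two degree functions agree outside the image of $|a|\cap B(x,50)$, which has measure at most $C\eta$.

(iii) If $w(p,t)\ne0$, then $p\in\pi(|s|\cap B(x,23))$.
\end{proof}

\subsection{Removing the part of multiplicity zero}

\begin{lemma}\label{lem:remove}
Let $\Ga$ be torsion-free. Let $A\subset M$ be closed, and suppose that $X\to M$ is isometric on every ball of radius $200$ centered outside $A$. Let $s$ be a finite $m$-chain with $|\partial s|\subset A$ and $\cH^m_\infty(|s|\setminus(A\cup K))\le\eta$. Put
\[
K'=\{x\in K:d(x,A)>100,\ \mult_x(s)\ne0\}.
\]
Then $s$ differs by a boundary from a finite chain whose support, outside $N_{102}(A)\cup N_{1/5}(K')$, has $m$-content at most $C(\kappa+\eta)$ in every unit ball of $M$.
\end{lemma}

\begin{proof}
Choose a maximal $\frac1{10}$-separated subset $\{x_i\}$ of $K\subset M$. Let $I_0$ be the set of $i$ with $d(x_i,A)>100$ and $\mult_{x_i}(s)=0$. For $i\in I_0$ we identify $B(x_i,200)$ with a ball in $X$ and choose a chart $\pi_i$. The charts show that a ball of radius $10$ contains at most $C$ of these points $x_i$.

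\emph{Cells and walls.} Put $g_i=\min_{j\ne i}\bigl(d(\cdot,x_j)-d(\cdot,x_i)\bigr)$. The cells $\{g_i>0\}$ are disjoint. For $i\in I_0$, define the wall
\[
\mathcal W_i=\{z\in K\cap B(x_i,1):|g_i(z)|\le10\kappa\}.
\]
Its image under $\pi_i$ lies within $C\kappa$ of a union of at most $C$ hyperplanes. So $\mathcal W_i$ is covered by $C\kappa^{1-m}$ sets of diameter $C\kappa$, and it has $m$-content at most $C\kappa$.

\emph{Flattening.} On a maximal $3\kappa$-separated subset of $K\cap B(x_i,100)$, the map $\pi_i$ has a $\frac32$-Lipschitz inverse. By the Kirszbraun theorem for $\CAT(0)$ targets \cite{LS}, this inverse extends to a $\frac32$-Lipschitz map $\iota_i\colon\R^m\to X$. Then $d(\iota_i\pi_iz,z)\le C\kappa$ on $B(x_i,1)\cap\{h\le2\kappa\}$.

Choose a $C/\kappa$-Lipschitz function $\chi_i$ with values in $[0,1]$, equal to $1$ on $O_i=\{g_i>\kappa,\ h<\kappa\}$ and to $0$ outside $\{g_i>0,\ h<2\kappa\}$. Define $\Psi\colon M\to M$ by moving $z$ the fraction $\chi_i(z)$ of the way to $\iota_i\pi_iz$, for all $i\in I_0$ at once. This map is $C$-Lipschitz, moves points by at most $C\kappa$, and is homotopic to the identity relative to $A$.

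After subdividing away from $A$, write $s=s'+\sum_{i\in I_0}s_i$, where $|s_i|\subset O_i$ and $|s'|$ misses every set $Z_i=\{g_i\ge2\kappa,\ h\le\kappa/2\}$. Then
\[
\Psi s=\Psi s'+\sum\iota_i\pi_is_i .
\]
Each point of $|s'|$ lies in $N_{101}(A)$, within $1/10$ of $K'$, in a wall, or in $|s|\setminus(A\cup K)$. So $\Psi s'$ satisfies the required bound.

\emph{Cancellation.} Let $p$ lie outside the images under $\pi_i$ of $\mathcal W_i$ and of $(|s|\cap B(x_i,60))\setminus K$. The fiber of $\pi_i$ over $p$ in $|s|\cap B(x_i,50)$ then lies in $K$ and has diameter at most $\kappa$. It either misses $O_i$ or lies in the interior of $Z_i$. So the degree of $\pi_is_i$ at $p$ is defined, and it equals either $0$ or $w(p,t)$ for every $t$.

Since $\mult_{x_i}(s)=0$, the set where this degree is undefined or non-zero has measure at most $C(\kappa+\eta)$. This set is a compact subset of the open unit ball. Hence $\pi_is_i$ differs by a boundary from a chain $s_i'$ supported in an arbitrarily small neighborhood of it. In $\R^m$, content and measure are comparable. So $\iota_is_i'$ has content at most $C(\kappa+\eta)$, and it lies in $B(x_i,2)$. The chain $\Psi s'+\sum\iota_is_i'$ is as required.
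\end{proof}

\subsection{Compression into a nerve}\label{sec:nerve}
We return to the original metric, and allow torsion again. Fix $0<r\le\mu/100$, and let $\{x_i\}$ be a maximal $r$-separated subset of $M\setminus T_\mu$. Cover $M$ by $T_\mu$ and the balls $B(x_i,4r)$. Every set of diameter at most $2r$ lies in a member of this cover, and the balls miss $N_r(T_{\mu/2})$.

Cover $X$ by the sets $T_\mu(G)$ and the components of the preimages of the balls. Such a component is bounded and has finite stabilizer, namely $\Ga_{8r}(\tilde x_i)$ for a lift $\tilde x_i$ of $x_i$. Let $L$ be the nerve of this cover, and let $L_0$ be the set of vertices $T_\mu(G)$. A partition of unity on $M$ gives an equivariant map $q\colon X\to L$ with $q(T_{\mu/2})\subset L_0$.

Let $E$ be the full simplex on the vertices of $L$. Its simplices outside $L_0$ have finite stabilizers. So $(E,L_0)$ computes $H_*(\Ga,\cE;W)$, and for $\epsilon\le\mu/2$ the natural map factors as
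\begin{equation}\label{eq:factor}
H_*(\Ga,\cP;W)=H_*(X,T^c_\epsilon;W)\xrightarrow{q_*}H_*(L,L_0;W)\to H_*(\Ga,\cE;W).
\end{equation}
For $A\subset M$, let $L_A$ be the union of $L_0$ and the simplices whose vertices, viewed as subsets of $X$, have a common point in $N_r(A)$. If $A$ is bounded, then $L_A$ has finitely many orbits of simplices outside $L_0$.

\begin{lemma}\label{lem:compress}
There is $c_m>0$ with the following property. Let $s$ be a finite $m$-chain with $|\partial s|\subset A\cup T_{\mu/2}$. Suppose that $|s|\setminus(A\cup T_{\mu/2})$ has $m$-content at most $c_mr^m$ in every $r$-ball of $M$. Then $q_*[s]=0$ in $H_m(L,L_A;W)$.
\end{lemma}

\begin{proof}
We use the width theorem \cite{LLNR}, \cite[Theorem 2.3]{Pap}. It says that a compact metric space whose $r$-balls have $m$-content at most $c_mr^m$ maps to an $(m-1)$-dimensional complex with fibers of diameter at most $r$.

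Apply it to $S=|s|\setminus N_{r/2}(A\cup T_{\mu/2})$. We get an open cover of $S$ of multiplicity at most $m$ by sets of diameter at most $2r$. So $S$ has a partition of unity, subordinate to our cover of $M$, with at most $m$ non-zero functions at each point.

Interpolate between this partition and the original one inside $N_r(A\cup T_{\mu/2})$. This defines an equivariant map $q'$ on $|s|$ with image in $L^{(m-1)}\cup L_A$. It is linearly homotopic to $q$ as a map of pairs. Finally, $H_m(L^{(m-1)}\cup L_A,L_A;W)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

So that the results also apply to Theorem \ref{thm:torsion}, we fix an integer $m\ge2$ and assume that
\begin{equation}\label{eq:H}
\text{either }\delta<m-1,\quad\text{or }\delta=m-1\text{ and }\Ga\text{ is torsion-free}.
\end{equation}
In the first case put $K_\ve=\emptyset$ for all $\ve$. In both cases Propositions \ref{prop:jac} and \ref{prop:gap} give, for every admissible $m$-chain $s$ and every $\ve>0$,
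\begin{equation}\label{eq:sum}
\sum_{j\ge0}\|F^js\|(M\setminus K_\ve)<\infty .
\end{equation}
For an admissible $(m+1)$-chain $a$, Proposition \ref{prop:jac} gives $\sum_j\Vol(F^ja)<\infty$.

Choose a small $R\le\mu/10^4$, and put $K=K_{R^3}$ and $r=R/100$. By Lemma \ref{lem:chart}(d), in units of $R$ the maps $\pi_x$ are charts for $K$ with $\kappa=O(R^{1/2})$. We apply Lemmas \ref{lem:mult} and \ref{lem:remove} in these units. We take $R$ and $\eta$ so small that Proposition \ref{prop:rigid} applies, and that the output of Lemma \ref{lem:remove} meets the content bound of Lemma \ref{lem:compress}. When $K=\emptyset$ we omit Lemma \ref{lem:remove} and put $K'=\emptyset$.

\subsection{Homology in degree $m$}

\begin{proposition}\label{prop:vanish}
Assume \eqref{eq:H}. If $H_m(\Ga,\cP;W)\ne0$ for some $W$, then $\delta=m-1$ and $\Ga$ is an $\HH^m$-lattice.
\end{proposition}

\begin{proof}
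Let $z$ be a relative cycle representing a non-zero class, and put $z_j=F^j\hat z$. Then $z_j-z_{j+1}=\partial F^j\tau\hat z$, so every $z_j$ represents $[z]$. By \eqref{eq:sum}, $\|z_j\|(M\setminus K_\ve)\to0$ for each $\ve>0$. Choose $J$ such that:
\begin{enumerate}
\item[$\bullet$] for all $j\ge J$, the set $|z_j|\setminus K$ has $m$-content at most $\eta R^m$;
\item[$\bullet$] the set $\bigcup_{j\ge J}|F^j\tau\hat z|$ has $(m+1)$-content at most $\eta R^{m+1}$.
\end{enumerate}

Discard the simplices of $z_J$ lying in $T^c_{\mu/4}$, and apply Lemma \ref{lem:remove} with $A=\overline{T_{\mu/4}}$. Note that $N_{102R}(A)\subset T_{\mu/2}$. If $K'$ were empty, Lemma \ref{lem:compress} would give $q_*[z]=0$ in $H_m(L,L_0;W)$. This contradicts \eqref{eq:inj} and \eqref{eq:factor}.

So $K'$ contains a point $x_0$, and in particular $\delta=m-1$. By Lemma \ref{lem:mult}(ii), $\mult_{x_0}(z_j)\ne0$ for all $j\ge J$.

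We now work in $X$. A ball meets only finitely many of its translates. So for any $x\in K$, even in the thin part, $z_j$ is $\eta_j$-close at $x$ with $\eta_j\to0$. Let $\Sigma'$ be the set of $x\in K$ such that $\mult_x(z_j)\ne0$ for all large $j$. It is non-empty. By Lemma \ref{lem:mult}(i), it contains every point of $K$ within $5R$ of one of its points.

Let $x\in\Sigma'$, let $\pi$ be a chart at $x$, and let $\ve>0$. The content of $(|z_j|\cap B(x,23R))\setminus K_\ve$ tends to $0$. By Lemma \ref{lem:mult}(iii), the compact set $\pi(K_\ve\cap\bar B(x,23R))$ therefore has full measure in $\{|p|<20R\}$, so it contains this ball. Letting $\ve\to0$ gives
\[
\pi\bigl(K_0\cap\bar B(x,23R)\bigr)\supset\{|p|<20R\}.
\]
In particular $K_0$ has a point within $\kappa R$ of $x$. So $\Sigma=\Sigma'\cap K_0$ is non-empty and satisfies the hypotheses of Proposition \ref{prop:rigid}. We obtain an invariant convex copy $Y$ of $\HH^m$ with $\partial_\infty Y=\Lambda$.

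After nearest point projection we may assume that $z$, and hence $\hat z$, lies in $Y$. The cycle $\hat z$ has locally constant degree on the connected manifold $\Ga\backslash Y$. The degree is non-zero because $[z]\ne0$. So $\hat z$ covers $\Ga\backslash Y$, and $\Vol(\Ga\backslash Y)\le\Vol(\hat z)<\infty$.
\end{proof}

\subsection{Bounded fillings}

\begin{proposition}\label{prop:fill}
Assume \eqref{eq:H}, and let $W=\prod_iW_i$ be a product of modules. Let $[y]\in H_{m-1}(\Ga,\cP;W)$ if $m\ge3$, and $[y]\in H_1(\Ga;W)$ if $m=2$. If every component $[y_i]$ is zero, then $[y]$ maps to zero in $H_{m-1}(\Ga,\cE;W)$.
\end{proposition}

\begin{proof}
If $m\ge3$, take $y$ to be a cycle relative to $T^c_{\mu/4}$. If $m=2$, take $y$ to be an absolute cycle and put $\hat y=y$. In both cases $\tau\hat y$ is an admissible $m$-chain.

By \eqref{eq:sum}, the measure $\sum_j\|F^j\tau\hat y\|$ is finite on $M\setminus K$. Choose a compact set $D\supset|y|$ in $M$ such that $\bigcup_j|F^j\tau\hat y|\setminus(K\cup D)$ has content less than $\eta R^m/2$. Put $A=D\cup\overline{T_{\mu/4}}$.

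Divide $K\cap\{d(\cdot,A)>100R\}$ into classes, by declaring two points equivalent if they are joined within this set by a sequence of steps of length at most $5R$. Since $M$ is proper, only finitely many classes meet $N_{200R}(D)$. Let $D_1$ be the union of $N_{102R}(D)$ with the $R/5$-neighborhoods of those among them that are bounded. The set $D_1$ is bounded and does not depend on $i$.

Fix $i$, and write $y_i=\partial s+e$ with $e$ in $T^c_{\mu/4}$, where $e=0$ if $m=2$. Then $\hat s=s-c(e)$ is admissible and has boundary $\hat y_i$. The same is true, for each $J$, of
\[
s_J=F^J\hat s+\sum_{j<J}F^j\tau\hat y_i .
\]
By \eqref{eq:sum}, for large $J$ the set $|s_J|\setminus(A\cup K)$ has content at most $\eta R^m$. Discard the simplices in $T^c_{\mu/4}$ and apply Lemma \ref{lem:remove}.

By Lemma \ref{lem:mult}(i) and (iii), the resulting set $K'$ is a union of bounded classes. Let $D_2$ be the $R/5$-neighborhood of those classes in $K'$ that miss $N_{200R}(D)$. Then $d(D_1,D_2)\ge4R$, and
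\[
N_{102R}(A)\cup N_{R/5}(K')\subset D_1\cup D_2\cup T_{\mu/2}.
\]
By Lemma \ref{lem:compress}, $q_*[y_i]=0$ in $H_{m-1}(L_{D_1}\cup L_{D_2},L_0;W_i)$. But $L_{D_1}\cap L_{D_2}=L_0$, and $q(y_i)$ lies in $L_{D_1}$. So $q_*[y_i]=0$ already in $H_{m-1}(L_{D_1},L_0;W_i)$.

The chain complex of $(L_{D_1},L_0)$ consists of finitely generated projective modules, so its homology commutes with products. Hence $q_*[y]=0$, and \eqref{eq:factor} finishes the proof.
\end{proof}

\subsection{From homology to cohomology}

\begin{lemma}\label{lem:cd}
Assume \eqref{eq:H}, and suppose that $H_m(\Ga,\cP;W)=0$ for all $W$. Then $\hd_\kk(\Ga,\cP)\le m-1$. Moreover:
\begin{enumerate}
\item[(i)] if $m\ge3$, then $\cd_\kk(\Ga,\cP)\le m-1$;
\item[(ii)] if $m=2$ and $\Ga$ is finitely generated, then $\Ga$ is virtually free, and free if it is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_*$ be a complex of countably generated free $\kk\Ga$-modules which computes the homology and cohomology of $(\Ga,\cP)$. It is exact in degrees at least $2$. Put $Q=C_{m-1}/\partial C_m$. Then $\operatorname{Tor}_1(W,Q)=H_m(\Ga,\cP;W)=0$ for all $W$. So $Q$ is flat, which gives the first assertion.

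(i) By a theorem of Raynaud and Gruson \cite[Part II, \S\S2.1--2.2]{RG}, a countably generated flat module $Q$ is projective if the map
\[
\Bigl(\prod W_i\Bigr)\otimes Q\to\prod(W_i\otimes Q)
\]
is injective for every family $(W_i)$. An element of the kernel is represented by an $(m-1)$-chain $y$ whose components are boundaries. Then $y$ is a cycle. By Proposition \ref{prop:fill} and \eqref{eq:inj}, it is a boundary. So $Q$ is projective, and $\cd_\kk(\Ga,\cP)\le m-1$.

(ii) Here $\delta\le1$. By Lemma \ref{lem:parabolic}, every $G\in\cE$ is a directed union of virtually cyclic groups. So $H_2(G;W)=0$ for all $W$, and the exact sequence of $(\Ga,\cP)$ gives $\hd_\kk(\Ga)\le1$.

Now let $W$ be a product of copies of $\kk\Ga$. Homology of virtually cyclic groups commutes with products, so $H_1(G;W)=0$ for all $G\in\cE$. Hence $H_1(\Ga;W)$ injects into $H_1(\Ga,\cE;W)$. Since $H_1(\Ga;\kk\Ga)=0$, Proposition \ref{prop:fill} gives $H_1(\Ga;W)=0$.

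By the Bieri--Eckmann criterion \cite[Section 1]{Bieri}, $\Ga$ is of type $FP_2$ over $\kk$. Its augmentation ideal is thus finitely presented and flat, hence projective. So $\cd_\kk(\Ga)\le1$, and the theorems of Stallings \cite{Stallings} and Dunwoody \cite{Dunwoody} apply.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
If $\Ga$ is an $\HH^m$-lattice, then $\delta=m-1$, and $(\Ga,\cP)$ is represented by a compact aspherical $m$-manifold and its boundary. So both dimensions equal $\delta+1$.

Otherwise put $m=\lceil\delta\rceil+1\ge2$. Proposition \ref{prop:vanish} and Lemma \ref{lem:cd} give
\[
\hd(\Ga,\cP)\le\lceil\delta\rceil<\delta+1 .
\]
If $\delta>1$, then $m\ge3$, and Lemma \ref{lem:cd}(i) gives the same bound for $\cd(\Ga,\cP)$.

Finally let $\delta\le1$ and let $\Ga$ be finitely generated. By Lemma \ref{lem:cd}(ii), $\Ga$ is free. Each $P\in\cP$ is free and locally cyclic, hence cyclic. Since $H_2(\Ga,\cP;\Q)=0$, the sum $\bigoplus_PH_1(P;\Q)$ embeds in $H_1(\Ga;\Q)$, so $\cP$ is finite. The complex $C_*$ can therefore be chosen finitely generated in each degree. Then $Q$ is finitely presented and flat, hence projective, and $\cd(\Ga,\cP)\le1<\delta+1$. \qed

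\section{Proof of Theorem \ref{thm:torsion} and an example}

\subsection{Groups with torsion}
Put $m=\lfloor\delta\rfloor+2$. Then $\delta<m-1$, so \eqref{eq:H} holds with no assumption on torsion. Proposition \ref{prop:vanish} and Lemma \ref{lem:cd} give $\hd_\Q(\Ga,\cP)\le\lfloor\delta\rfloor+1$. If $\delta\ge1$, then $m\ge3$, and they give the same bound for $\cd_\Q(\Ga,\cP)$.

If $\delta<1$ and $\Ga$ is finitely generated, then $m=2$, and $\Ga$ has a free subgroup of finite index by Lemma \ref{lem:cd}(ii). This subgroup is geometrically finite by the theorem of Liu and Wang \cite{LW}. It has the same limit set, conical points and bounded parabolic points as $\Ga$. So $\Ga$ is geometrically finite. \qed

\subsection{An infinitely generated example}

\begin{proposition}\label{prop:example}
There is a torsion-free discrete group of isometries of a proper $\CAT(-1)$ space, without parabolic elements, which has $\delta=1$ and cohomological dimension $2$ and is not finitely generated. In particular, it is not an $\HH^2$-lattice.
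\end{proposition}

\begin{proof}
We will choose small numbers $\ell_1>\ell_2>\cdots\to0$ inductively. Form a hyperbolic surface $S_j$ from two pairs of pants, with cuff lengths $(\ell_j,1,1)$ and $(2\ell_{j+1},1,1)$, by gluing the cuffs of length $1$ of one to those of the other. Call the boundary curves of lengths $\ell_j$ and $2\ell_{j+1}$ \emph{left} and \emph{right}. Attach the right boundary of $S_j$ to the left boundary of $S_{j+1}$ by a locally isometric double covering.

Let $X$ be the universal cover of the resulting space, and $\Ga$ its fundamental group. Then $X$ is a tree of convex pieces of $\HH^2$ glued along lines, and it is a proper $\CAT(-1)$ space. Each $S_1\cup\dots\cup S_j$ is compact and locally convex, so $\Ga$ has no parabolic elements. Since $H_1(\Ga)$ contains $\Z[1/2]$, the group is neither finitely generated nor free. So $\cd(\Ga)=2$ by the Stallings--Swan theorem. Both boundary lengths of $S_j$ tend to zero, so $\delta(\pi_1S_j)\to1$, and $\delta\ge1$. It remains to make the Poincar\'e series converge at exponent $1$.

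Let $p$ be a boundary point of a piece lying over $S_j$. Consider $\sum e^{-d(p,\lambda)}$, over the boundary lines $\lambda$ of this piece that do not contain $p$. The half-planes behind these lines are disjoint, so comparison with visual angles bounds the sum by a universal constant.

The part of the sum over right lines is at most $C_j\ell_{j+1}$, where $C_j$ denotes constants depending only on $\ell_j$. Indeed, the right lines have disjoint collars of width $\log(1/\ell_{j+1})$. The point $p'$ where the perpendicular from $p$ to $\lambda$ enters its collar is within $C_j$ of a left line. By area, each unit segment of a left line is that close to at most $C_j$ collars. So $\sum e^{-d(p,p')}$ is at most $C_j$ times the integral of $e^{-d(p,\cdot)}$ over all left lines, and that integral is universally bounded.

Take $o$ on a left line over $S_1$. The geodesic from $o$ to $\gamma o$ leaves successive pieces through lines $\lambda_1,\dots,\lambda_n$, the last of which contains $\gamma o$. Put $p_0=o$, and let $p_i$ be the projection of $p_{i-1}$ to $\lambda_i$. Distinct lines are at distance at least $1$, so for a universal constant $C$,
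\[
d(o,\gamma o)\ge\sum_id(p_{i-1},\lambda_i)+d(p_n,\gamma o)-Cn .
\]
The sum of $e^{-d(p_n,\gamma o)}$ over the orbit points on $\lambda_n$ is bounded. Give the $i$-th step the weight $e^{C-d(p_{i-1},\lambda_i)}$.

A left exit from a piece over $S_j$ leads to one of two pieces over $S_{j-1}$, or ends the path if $j=1$. A right exit leads to one of two pieces, over $S_j$ or $S_{j+1}$. So, for a universal $C'\ge1$, left exits have total weight at most $C'$, and right exits have total weight at most $C'C_j\ell_{j+1}$.

Multiply the weight of each step by $2C'$ raised to the change in $j$. This changes the weight of every complete path by the same factor. Left exits now have total weight at most $1/2$. Right exits have total weight at most $1/4$, provided $\ell_{j+1}$ is small enough in terms of $\ell_j$. Hence the series converges.
\end{proof}

\end{document}
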